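\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\co}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fp}{\mathfrak p}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
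\title{Leopoldt regulators and linear forms in $p$-adic logarithms for varying $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field which is abelian over $\Q$ or over an imaginary quadratic field. By Brumer's theorem, the $p$-adic regulator map of $K$ is injective for every prime $p$. Gras has conjectured that its elementary divisors are trivial when $p$ is large, but the bounds for their valuations which come from Baker's method are of size $p^{1-o(1)}$ at best. We prove that these valuations are bounded independently of $p$ outside a set of primes of arbitrarily small density, with a power saving in the size of the exceptional set. For an arbitrary number field we prove the same for one third of the elementary divisors. The proof uses a single auxiliary polynomial for many primes at once.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
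Let $K$ be a number field, $\cE$ its group of units modulo torsion, and $r$ the rank of $\cE$. We suppose $r\geq 1$. For an odd prime $p$ which is unramified in $K$, the $p$-adic logarithm gives a map
\begin{equation}\label{equ: reg}
  \tfrac{1}{p}\log:\ \Z_p\otimes_{\Z}\cE \lra \Z_p\otimes_{\Z}\co_K .
\end{equation}
Write its elementary divisors as $p^{e_1(p)},\dots,p^{e_r(p)}$, with $0\leq e_1(p)\leq\cdots\leq e_r(p)\leq\infty$. Leopoldt's conjecture says that $e_r(p)$ is finite. Gras (\cite{Gr}) has conjectured that $e_r(p)=0$ for all large $p$, in other words that $K$ is $p$-rational for all large $p$.

For a given $p$, there are two basic results. Let us say that $K$ is \emph{multiplicity free} if no irreducible representation of $\Aut(K)$ occurs twice in $\overline{\Q}\otimes\cE$. This holds when $K$ is abelian over $\Q$ or over an imaginary quadratic field, and also for imaginary Galois fields with group $A_4$. For such fields $e_r(p)$ is finite, by the theorem of Baker--Brumer (\cite{Ax}, \cite{Bru}, \cite{EKW}). For arbitrary $K$, at least half of the $e_i(p)$ are finite, by a theorem of Waldschmidt (\cite{Wa81}).

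Very little is known when $p$ varies. The estimates for linear forms in $p$-adic logarithms contain a factor which is essentially the size of the residue field. Even for $r=1$, the best ones (\cite{St}, \cite{Yu}) bound $e_r(p)$ only by a quantity of size $p^{1-o(1)}$. Under the $abc$ conjecture, one knows for certain fields that $e_r(p)=0$ for infinitely many $p$ (\cite{MR}, following \cite{Si}). Recently, a determinant method of Matsusaka (\cite{Ma}) and Bachmann (\cite{Ba}) has given unconditional results for some particular numbers, and it is proved in \cite{WSS} that $e_1(p)=0$ for a positive proportion of primes when $K=\Q(\sqrt5)$. We know of no earlier unconditional bound which is independent of $p$ and applies to all the fields covered by Brumer's theorem.

We prove such a bound outside a small set of primes. Let $\pi(R)$ be the number of primes up to $R$.

\begin{theorem}[cf. Thm.\ref{thm: multfree}]\label{thm: A}
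Suppose $K$ is multiplicity free. For all integers $E\geq 3$ and all $R\geq E^{4r}$, one has
\begin{equation*}
  \#\{p\leq R\ |\ e_r(p)\geq E\}\ \ll_K\ \pi(R)\,E^{-\frac{1}{r+1}}\log E .
\end{equation*}
\end{theorem}

Thus if $\psi(p)$ tends to infinity, however slowly, then $e_r(p)\leq\psi(p)$ for a set of primes of density one. The same bound then holds for the valuation of the order of the torsion group of abelian $p$-ramification, and for the valuations of the numbers $L_p(1,\chi)$ (Cor.\ref{cor: torsion}, Cor.\ref{cor: Lp}). Without any hypothesis on $K$, we obtain

\begin{theorem}[cf. Thm.\ref{thm: third}]\label{thm: B}
Let $K$ be any number field and $t$ an integer with $0\leq t<r/3$. For all integers $E\geq 3$ and all $R\geq E^{4r}$, one has
\begin{equation*}
  \#\{p\leq R\ |\ e_{t+1}(p)\geq E\}\ \ll_K\ \pi(R)\,E^{-\frac{1}{2}(1-\frac{3t}{r})}\log E .
\end{equation*}
\end{theorem}

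These results fall short of Gras's conjecture, since they do not produce primes with $e_r(p)=0$. They give no new case of Leopoldt's conjecture, and the proportion $1/3$ is smaller than Waldschmidt's $1/2$. What is new is that the bounds do not depend on $p$.

Theorem \ref{thm: A} is deduced from an estimate for an arbitrary linear form in logarithms (Thm.\ref{thm: linear}). We explain its proof in the simplest case. Let $\alpha=(\alpha_1,\dots,\alpha_d)$ be multiplicatively independent rational numbers, and let $\beta_1,\dots,\beta_d$ be algebraic numbers which are linearly independent over $\Q$. Suppose that $\sum_i\beta_i\log_p\alpha_i$ is divisible by $p^E$ for a proportion $\theta$ of the primes $p\in(U,2U]$. Let $W$ be the hyperplane of $\Lie\bG_m^d$ defined by the $\beta_i$, and let $L$ be a large constant. One constructs a polynomial $F$ on $\bG_a\times\bG_m^d$ which vanishes to order $E$ along $\Lie\bG_a\oplus W$ at the points $(u,\alpha^u)$, $0\leq u<3LU$. Now consider the points
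\begin{equation*}
  (x,\alpha^{x+y}),\qquad 0\leq x<LU,\quad 0\leq y<L .
\end{equation*}
They do not depend on $p$. By Fermat's theorem, for \emph{each} $p\in(U,2U]$ such a point is congruent modulo $p$ to $(u,\alpha^u)$ with $u=x+py$. If $p$ is one of our primes, the difference of the two points lies in the direction of $\Lie\bG_a\oplus W$ modulo $p^E$. Hence the derivatives of $F$ of order at most $E/2$ at $(x,\alpha^{x+y})$ are divisible by an integer of size $\exp(\theta UE/2)$. The large number of conditions imposed on $F$ is absorbed by its degree on $\bG_a$, and these derivatives have size only $\exp(O(UE^{d/(d+1)}\log E))$. So they vanish unless $\theta$ is small, and their vanishing contradicts Philippon's zero estimate.

Extrapolation by means of Frobenius congruences at many primes goes back to Dobrowolski (\cite{Do}), and the comparison of $\alpha^p$ with the image of $\alpha$ under a Frobenius automorphism is used by Amoroso and Dvornicich (\cite{AD}). The use of binomial polynomials on $\bG_a$ is due to Fel'dman (\cite{Fe}). Summing a hypothetical extra divisibility over all the primes of an interval is also the principle of \cite{Ma} and \cite{Ba}.

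\section{Notations and preliminaries}\label{sec: 1}
Let $N\subset\bC$ be a Galois extension of $\Q$ of finite degree $g$. Let $\fp$ be a prime of $N$ above an odd prime $p$ which is unramified in $N$. We denote by $\co_{\fp}$ the completion of $\co_N$ at $\fp$, by $v_{\fp}$ its valuation (so $v_{\fp}(p)=1$), and by $\sigma_{\fp}\in\Gal(N/\Q)$ the arithmetic Frobenius. The logarithm $\log_{\fp}:\co_{\fp}^{\times}\to p\co_{\fp}$ restricts to an isomorphism on $1+p\co_{\fp}$, with inverse $\exp$. If $a\in N^{\times}$ is a unit at $\fp$, then $\sigma_{\fp}(a)a^{-p}\in 1+p\co_{\fp}$, and we put
\begin{equation}\label{equ: phi}
  \phi_{\fp}(a):=\log_{\fp}\sigma_{\fp}(a)-p\log_{\fp}a,\qquad\text{so that}\qquad \sigma_{\fp}(a)=a^p\exp\phi_{\fp}(a).
\end{equation}
These maps are applied to vectors coordinate by coordinate. When we count primes, we omit the finitely many for which the condition under study is not defined.

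\begin{definition}
A \emph{datum} consists of a field $N$ as above, integers $\ell,d\geq 1$, a homomorphism $\alpha:\Z^{\ell}\to(N^{\times})^d$, and an $N$-vector subspace $W\subseteq N^d$.
\end{definition}

Given a datum, we fix a basis $w_1,\dots,w_h$ of $W$ contained in $\co_N^d$. Unless otherwise stated, the constants $C_0,C_1,\dots$ and those implied by $\ll$ and $O(\cdot)$ depend only on the datum and this basis.

Put $G:=\bG_a^{\ell}\times\bG_m^d$, with coordinates $X_1,\dots,X_{\ell},Z_1,\dots,Z_d$. Put $\partial_i:=\partial/\partial X_i$. For a vector $v=(v_1,\dots,v_d)$ put $D_v:=\sum_k v_kZ_k\,\partial/\partial Z_k$. These derivations commute with each other. Let $\cW\subseteq\Lie G_{\bC}$ be the span of $\partial_1,\dots,\partial_{\ell},D_{w_1},\dots,D_{w_h}$. For $\sigma\in\Gal(N/\Q)$, define a homomorphism
\begin{equation*}
  \gamma_{\sigma}:\Z^{\ell}\times\Z^{\ell}\lra G(N),\qquad (x,y)\longmapsto\big(x,\ \alpha(x)\cdot\sigma(\alpha(y))\big).
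\end{equation*}
To a subtorus $T\subseteq\bG_m^d$ we attach three integers:
\begin{itemize}
  \item $b(T)$, the codimension of $T$;
  \item $c(T)$, the dimension of the image of $W$ in $\Lie(\bG_m^d/T)$;
  \item $\lambda(T)$, the rank of the image of $\alpha(\Z^{\ell})$ in $\bG_m^d/T$.
\end{itemize}

\begin{definition}\label{def: deg}
Let $t\geq 0$ and $E\geq 1$ be integers. Let $\fp$ be a prime of $N$ above an odd unramified prime $p$, such that the coordinates of all the $\alpha(y)$ are units above $p$. We say that $\fp$ is \emph{$(t,E)$-degenerate} if there is a direct summand $V$ of $\co_{\fp}^d$, of rank at most $t$, which contains $w_1,\dots,w_h$ and satisfies
\begin{equation*}
  \phi_{\fp}(\alpha(y))\in V+p^E\co_{\fp}^d\qquad\text{for all } y\in\Z^{\ell}.
\end{equation*}
\end{definition}

\subsection*{Zero estimates}
Every connected algebraic subgroup of $G_{\bC}$ has the form $A\times T$, with $A$ a vector subspace of $\bG_a^{\ell}$ and $T$ a subtorus of $\bG_m^d$. We use Philippon's theorem in the following form, in which the degree of the obstructing subgroup has been replaced by its trivial lower bound.

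\begin{theorem}[{\cite[Thm.2.1]{Ph}, see also \cite[Thm.8.1]{Wa00}}]\label{thm: zero}
Let $\Sigma\subset G(\bC)$ be a finite set containing the identity, and let $S\geq 0$ and $n,J\geq 1$ be integers. Let $F\in\bC[X,Z]$ be non-zero, of degree at most $n$ in each $X_i$ and at most $J$ in each $Z_k$. Suppose that all the derivatives of $F$ along $\cW$ of order at most $(\ell+d)S$ vanish at every product of $\ell+d$ elements of $\Sigma$. Then there is a connected algebraic subgroup $G'=A\times T\neq G_{\bC}$ such that, if $a$ denotes the codimension of $A$,
\begin{equation*}
  (S+1)^{a+c(T)}\cdot\#\big(\Sigma G'/G'\big)\ \ll_{\ell,d}\ n^{a}J^{b(T)} .
\end{equation*}
\end{theorem}

Note that $a+c(T)$ is the dimension of $\cW/(\cW\cap\Lie G')$.

\section{Auxiliary polynomials}\label{sec: 2}
In this section we fix a datum, an integer $t\geq 0$, and positive integers $E,L,J,\nu,U$ such that
\begin{equation}\label{equ: range}
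  E\geq 3,\qquad J\leq E,\qquad \nu\leq E,\qquad U\geq E^2 .
\end{equation}
We put $n:=\nu U$, and
\begin{equation*}
  \Omega:=\big\{(x,y)\in\Z^{\ell}\times\Z^{\ell}\ \big|\ 0\leq x_i<LU,\ 0\leq y_i<L\big\},\qquad
  \Omega_0:=\big\{u\in\Z^{\ell}\ \big|\ 0\leq u_i<3LU\big\}.
\end{equation*}

\subsection{Binomial polynomials}
Let $\delta$ be the greatest common divisor of $n!$ and $\mathrm{lcm}(1,\dots,n)^E$. For $0\leq\tau<n$, consider the polynomial in one variable $\Delta_{\tau}(Y):=\delta\binom{Y}{\tau}$.

\begin{lemma}\label{lem: binom}
Let $0\leq\tau<n$.

(1) For integers $x\geq 0$ and $0\leq s\leq E$, the number $\Delta_{\tau}^{(s)}(x)/s!$ is an integer of absolute value at most $2^{x+n}\delta$.

(2) If $p>U$ is prime, then $\Delta_{\tau}\in\Z_p[Y]$.

(3) One has $\log\delta\ll n\log E$, with an absolute constant.
\end{lemma}

\begin{proof}
(1) We have $\binom{x+Y}{\tau}=\sum_i\binom{x}{\tau-i}\binom{Y}{i}$, and $\binom{Y}{i}=\pm\frac{Y}{i}\prod_{0<k<i}(1-\frac{Y}{k})$ for $i\geq 1$. Hence the denominator of the coefficient of $Y^s$ in $\binom{x+Y}{\tau}$ divides $\mathrm{lcm}(1,\dots,n)^s$. It also divides $n!$, so it divides $\delta$. For $|Y|=1$ one has $\big|\binom{x+Y}{\tau}\big|\leq\binom{x+\tau}{\tau}\leq 2^{x+n}$, and the bound follows from Cauchy's inequality.

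(2) We may suppose $p\leq n$. Since $n<p^2$, we have $v_p(n!)=\lfloor n/p\rfloor\leq\nu\leq E$. Therefore $v_p(\delta)=v_p(n!)$.

(3) A prime $q\leq n$ contributes at most $\min\big(E\log n,\ \frac{n\log q}{q-1}\big)$ to $\log\delta$. Use the first bound for $q\leq n/E$ and the second for $q>n/E$. As $n/E\geq\sqrt n$, the first sum is $O(n)$ by Chebyshev's estimate. The second is $n(\log E+O(1))$ by Mertens' estimate.
\end{proof}

\subsection{Translation by Frobenius}
The next lemma transfers divisibility from the points indexed by $\Omega_0$ to the more numerous points indexed by $\Omega$.

\begin{lemma}\label{lem: frob}
Let $\fp$ be a $(t,E)$-degenerate prime above $p\in(U,2U]$, and let $V$ be as in Def.\ref{def: deg}. Let $F\in\co_{\fp}[X,Z]$. Suppose that
\begin{equation}\label{equ: cond}
  (\cD F)(u,\alpha(u))\equiv 0\pmod{p^E}
\end{equation}
for all $u\in\Omega_0$ and all products $\cD$ of fewer than $E$ derivations among the $\partial_i$ and the $D_v$, $v\in V$. Then
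\begin{equation*}
  v_{\fp}\big((\cD F)(\gamma_{\sigma_{\fp}}(x,y))\big)\geq E/2
\end{equation*}
for all $(x,y)\in\Omega$ and all products $\cD$ of at most $E/2$ derivations among the $\partial_i$ and the $D_{w_k}$.
\end{lemma}

\begin{proof}
Put $u:=x+py$, which lies in $\Omega_0$. Write $\phi_{\fp}(\alpha(y))=v+p^Ev'$ with $v\in V$ and $v'\in\co_{\fp}^d$. Then $v\in p\co_{\fp}^d$, and $v\in pV$ because $V$ is a direct summand. By (\ref{equ: phi}),
\begin{equation*}
  \gamma_{\sigma_{\fp}}(x,y)=\big(u-py,\ \alpha(u)\exp\phi_{\fp}(\alpha(y))\big)\equiv\big(u-py,\ \alpha(u)\exp v\big)\pmod{p^E}.
\end{equation*}
The polynomial $H:=\cD F$ has coefficients in $\co_{\fp}$, so it is enough to consider its value at the last point. Let $\nabla:=-\sum_iy_i\partial_i+D_{v/p}$. Taylor's formula gives
\begin{equation*}
  H\big(u-py,\ \alpha(u)\exp v\big)=\sum_{m\geq 0}\frac{p^m}{m!}\,(\nabla^mH)(u,\alpha(u)).
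\end{equation*}
The numbers $p^m/m!$ and $(\nabla^mH)(u,\alpha(u))$ lie in $\co_{\fp}$. For $m<E/2$, the second one is divisible by $p^E$ by (\ref{equ: cond}), since the $w_k$ and $v/p$ belong to $V$. For $m\geq E/2$, the first one has valuation at least $\min(m,p-1)\geq E/2$.
\end{proof}

\subsection{Construction and extrapolation}
From now on we suppose in addition that
\begin{equation}\label{equ: count}
  \nu^{\ell}J^d\ \geq\ 4g^2(3L)^{\ell}E^{\ell+t}.
\end{equation}

\begin{proposition}\label{prop: aux}
There is a constant $C_1$ with the following property. Let $\sigma\in\Gal(N/\Q)$, and let $\cP$ be a set of $(t,E)$-degenerate primes $\fp$ with $\sigma_{\fp}=\sigma$, lying above distinct primes $p\in(U,2U]$. Suppose that
\begin{equation}\label{equ: many}
  \Theta:=\sum_{\fp\in\cP}\log p\ >\ C_1U\,\frac{\nu\log E+LJ}{E}.
\end{equation}
Then there is a non-zero $F\in\Q[X,Z]$, of degree less than $n$ in each $X_i$ and less than $J$ in each $Z_k$, all of whose derivatives along $\cW$ of order at most $E/2$ vanish on $\gamma_{\sigma}(\Omega)$.
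\end{proposition}

\begin{proof}
We look for $F$ in the form
\begin{equation*}
  F=\sum_{0\leq\tau_i<n}\ \sum_{0\leq j_k<J}f_{\tau,j}\,\Delta_{\tau_1}(X_1)\cdots\Delta_{\tau_{\ell}}(X_{\ell})\,Z_1^{j_1}\cdots Z_d^{j_d},\qquad f_{\tau,j}\in\Z .
\end{equation*}
There are $M:=(\nu U)^{\ell}J^d$ unknowns. By Lem.\ref{lem: binom}(2), $F$ has coefficients in $\co_{\fp}$ for every $\fp\in\cP$.

For each $\fp\in\cP$, choose $V$ as in Def.\ref{def: deg} and impose the congruences (\ref{equ: cond}). It suffices to do so for the monomials $\cD$ in the $\partial_i$ and in the $D_v$ with $v$ in a basis of $V$. This gives at most $(3LU)^{\ell}E^{\ell+t}$ linear conditions with values in $\co_{\fp}/p^E$, a group of order at most $p^{gE}$. The conditions for all $\fp\in\cP$ together thus define a subgroup of $\Z^M$ whose index $I$ satisfies
\begin{equation*}
  \log I\leq gE\Theta\,(3LU)^{\ell}E^{\ell+t}.
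\end{equation*}
By the box principle, this subgroup contains a non-zero vector whose coordinates are at most $I^{1/M}$ in absolute value. By (\ref{equ: count}) we obtain $F\neq 0$ with
\begin{equation}\label{equ: height}
  |f_{\tau,j}|\leq\exp\big(E\Theta/4g\big).
\end{equation}

Let $(x,y)\in\Omega$, and let $\cD$ be a product of at most $E/2$ derivations among the $\partial_i$ and the $D_{w_k}$. Let $B\geq 1$ be a common denominator of the coordinates of the images under $\alpha$ of the standard basis of $\Z^{\ell}$. The value at $\gamma_{\sigma}(x,y)$ of a monomial $Z^j$ occurring in $F$ is a product of at most $2\ell dLJU$ of these coordinates and their conjugates. Moreover $D_{w_k}Z^j=\langle w_k,j\rangle Z^j$, with $\langle w_k,j\rangle\in\co_N$. By Lem.\ref{lem: binom}(1), the number
\begin{equation*}
  \eta:=B^{2\ell dLJU}\,(\cD F)(\gamma_{\sigma}(x,y))
\end{equation*}
therefore lies in $\co_N$, and each of its conjugates has absolute value at most
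\begin{equation*}
  M\cdot\max|f_{\tau,j}|\cdot\big(E!\,2^{LU+n}\delta\big)^{\ell}\cdot O(J)^{E}\cdot e^{O(LJU)} .
\end{equation*}
By (\ref{equ: range}), both $\log M$ and $E\log E$ are $O(U)$. Using (\ref{equ: height}) and Lem.\ref{lem: binom}(3), we find a constant $C_0$ such that
\begin{equation*}
  |N_{N/\Q}(\eta)|\leq\exp\big(E\Theta/4+C_0U(\nu\log E+LJ)\big).
\end{equation*}
On the other hand, Lem.\ref{lem: frob} gives $v_{\fp}(\eta)\geq E/2$ for every $\fp\in\cP$. If $\eta\neq 0$, it follows that $|N_{N/\Q}(\eta)|\geq\exp(E\Theta/2)$. This contradicts (\ref{equ: many}) if we take $C_1:=4C_0$. Hence $\eta=0$.
\end{proof}

\section{Linear forms in logarithms and $p$-adic regulators}\label{sec: 3}
\subsection{Counting degenerate primes}
All our results follow from the next proposition. We derive them first, and prove the proposition in \S\ref{sec: proof}.

\begin{proposition}\label{prop: key}
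For every datum there is a constant $C\geq 1$ with the following property. Let $t\geq 0$, $E\geq 3$ and $L,J,\nu\geq 1$ be integers such that
\begin{enumerate}
  \item $L>C$, $J\leq E$ and $\nu\leq E$;
  \item $\nu^{\ell}J^d\geq 4g^2(3L)^{\ell}E^{\ell+t}$;
  \item $(EL^2/\nu)^{\lambda(T)}E^{c(T)}>CJ^{b(T)}$ for every subtorus $T\neq\bG_m^d$.
\end{enumerate}
Then for $R\geq E^{2(\ell+d)}$, the number of primes $p\leq R$ which lie below a $(t,E)$-degenerate prime is
\begin{equation*}
  \ll\ \pi(R)\,\frac{\nu\log E+LJ}{E}.
\end{equation*}
\end{proposition}

In the three theorems below we may suppose that $E$ is large, since for bounded $E$ the statements hold after enlarging the implied constant.

\subsection{Linear forms in logarithms}
\begin{theorem}\label{thm: linear}
Let $\alpha_1,\dots,\alpha_d\in N^{\times}$ and $\beta_1,\dots,\beta_d\in N$. Suppose that $\xi:=\sum_i\beta_i\otimes\alpha_i$ is non-zero in $N\otimes_{\Z}N^{\times}$. For all integers $E\geq 3$ and all $R\geq E^{2d+2}$, one has
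\begin{equation*}
  \#\Big\{p\leq R\ \Big|\ v_{\fp}\Big(\sum_i\beta_i\,\phi_{\fp}(\alpha_i)\Big)\geq E\text{ for some }\fp\mid p\Big\}\ \ll\ \pi(R)\,E^{-\frac{1}{d+1}}\log E,
\end{equation*}
where the implied constant depends only on $N$, the $\alpha_i$ and the $\beta_i$.
\end{theorem}

\begin{proof}
Two expressions for $\xi$ give the same linear form at all but finitely many $\fp$. We may thus suppose that $d$ is minimal. Then the $\alpha_i$ are multiplicatively independent and the $\beta_i$ are linearly independent over $\Q$.

Consider the datum with $\ell=1$, $\alpha(x)=(\alpha_1^x,\dots,\alpha_d^x)$, and $W$ the hyperplane $\sum_i\beta_iz_i=0$. Suppose that the $\beta_i$ are units at $\fp$. The kernel $V$ of $z\mapsto\sum_i\beta_iz_i$ on $\co_{\fp}^d$ is then a direct summand of rank $d-1$, and the kernel of this map modulo $p^E$ is $V+p^E\co_{\fp}^d$. Hence the primes $\fp$ of the statement are $(d-1,E)$-degenerate, apart from a finite set which does not depend on $E$.

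Let $T\neq\bG_m^d$ be a subtorus. By multiplicative independence, $\lambda(T)=1$. If $T$ is trivial, then $b(T)=d$ and $c(T)=d-1$. Otherwise $\Lie T$ contains a non-zero rational vector, which cannot lie in $W$, so $c(T)=b(T)$.

We apply Prop.\ref{prop: key} with $t=d-1$, with a fixed integer $L>24g^2C$, and with
\begin{equation*}
  J:=\big\lceil E^{d/(d+1)}\big\rceil,\qquad \nu:=\big\lceil 12g^2L\,E^d/J^d\big\rceil .
\end{equation*}
Both $J$ and $\nu$ are $O(E^{d/(d+1)})$, so (1) holds for large $E$. Condition (2) holds by the choice of $\nu$. We have $\nu\leq 24g^2LE^d/J^d$, hence $E^dL^2/\nu>CJ^d$, which is (3) for the trivial torus. For the other tori, (3) follows from $EL^2/\nu\geq L^2>C$ and $E\geq J$. Finally $\nu\log E+LJ\ll E^{d/(d+1)}\log E$.
\end{proof}

\begin{remark}
If the $\alpha_i$ are rational, or if $p$ splits completely in the field that they generate, then $\phi_{\fp}(\alpha_i)=(1-p)\log_{\fp}\alpha_i$. In these cases the theorem bounds the valuation of $\sum_i\beta_i\log_{\fp}\alpha_i$ itself.
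\end{remark}

\begin{corollary}\label{cor: Lp}
Let $\chi$ be a non-trivial even primitive Dirichlet character, and put $d:=[\Q(\chi):\Q]$. Let $E\geq 3$ and $R\geq E^{2d+2}$. The number of primes $p\leq R$ such that $L_p(1,\chi)$ is divisible by $p^E$, for some embedding of $\Q(\chi)$ in $\overline{\Q_p}$, is $\ll_{\chi}\pi(R)E^{-1/(d+1)}\log E$.
\end{corollary}

\begin{proof}
Let $f$ be the conductor of $\chi$, let $\zeta:=e^{2\pi i/f}$, and let $\tau(\chi)$ be the Gauss sum. Put $N:=\Q(\chi,\zeta)$ and $\xi:=\sum_{a}\overline{\chi}(a)\otimes(1-\zeta^a)$, where $a$ runs over $(\Z/f\Z)^{\times}$. Then $\xi\neq 0$, because $\sum_a\overline{\chi}(a)\log|1-\zeta^a|$ is a non-zero multiple of $L(1,\chi)$. Expanding the $\overline{\chi}(a)$ in a $\Z$-basis of $\Z[\chi]$, we can write $\xi$ as a sum of $d$ pure tensors. For $p\nmid f$ we have $\sigma_{\fp}(\zeta)=\zeta^p$, so Leopoldt's formula (\cite[Thm.5.18]{Was}) reads
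\begin{equation*}
  L_p(1,\chi)=-\Big(1-\frac{\chi(p)}{p}\Big)\frac{\tau(\chi)}{f}\sum_a\overline{\chi}(a)\log_{\fp}(1-\zeta^a)
  =\frac{\tau(\chi)}{fp}\sum_a\overline{\chi}(a)\,\phi_{\fp}(1-\zeta^a).
\end{equation*}
Since $\tau(\chi)/f$ is a unit at $\fp$, the corollary follows from Thm.\ref{thm: linear}.
\end{proof}

\subsection{Elementary divisors of the regulator map}
Let $K$, $\cE$, $r$ and $e_i(p)$ be as in the introduction. We view $K$ as a subfield of $\bC$, and we fix fundamental units $\varepsilon_1,\dots,\varepsilon_r$.

\begin{theorem}\label{thm: multfree}
Suppose $K$ is multiplicity free. For all integers $E\geq 3$ and all $R\geq E^{4r}$, the number of primes $p\leq R$ with $e_r(p)\geq E$ is $\ll_K\pi(R)E^{-1/(r+1)}\log E$.
\end{theorem}

\begin{proof}
The reduction to linear forms is an integral version of the argument of \cite{Ax} and \cite{EKW}. Put $\Gamma:=\Aut(K)$, and let $N$ be a Galois field containing $K$ and the roots of unity of order $\#\Gamma$. Then $N\otimes\cE$ is a sum of pairwise non-isomorphic absolutely irreducible representations of $\Gamma$, where $\Gamma$ acts on the second factor. In each of them choose a non-zero vector $\xi=\sum_{i=1}^r\beta_i\otimes\varepsilon_i$ with $\beta_i\in\co_N$. This gives a finite set $\Xi$, which does not depend on $p$.

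Let $p$ be odd, unramified in $N$ and prime to $\#\Gamma$, and let $\fp\mid p$. Suppose that $e_r(p)\geq E$. Let $\cK$ be the kernel of the $\co_{\fp}$-linear map
\begin{equation*}
  \co_{\fp}\otimes_{\Z}\cE\lra(\co_{\fp}/p^E)\otimes_{\Z}\co_K
\end{equation*}
induced by (\ref{equ: reg}). It is an $\co_{\fp}[\Gamma]$-submodule, and it contains a vector which is not divisible by $p$ in $\co_{\fp}\otimes\cE$.

The ring $\co_{\fp}[\Gamma]$ is a product of matrix algebras over $\co_{\fp}$. By hypothesis, $\co_{\fp}\otimes\cE$ is the direct sum of the standard modules of some of these factors, each taken once. Our vector has a component which is not divisible by $p$. This component belongs to $\cK$, and it generates the standard module in which it lies. Therefore $\cK$ contains a whole summand, and so contains some $\xi\in\Xi$. This means that
\begin{equation*}
  \sum_i\beta_i\log_{\fp}\iota(\varepsilon_i)\equiv 0\pmod{p^{E+1}}
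\end{equation*}
for every embedding $\iota:K\to N$. Taking for $\iota$ the inclusion and the restriction of $\sigma_{\fp}$, we get $v_{\fp}\big(\sum_i\beta_i\phi_{\fp}(\varepsilon_i)\big)\geq E$. It remains to apply Thm.\ref{thm: linear}, with $d=r$, to each element of $\Xi$.
\end{proof}

Let $\cT_p$ be the torsion subgroup of the Galois group of the maximal abelian pro-$p$ extension of $K$ unramified outside $p$.

\begin{corollary}\label{cor: torsion}
Suppose $K$ is multiplicity free.

(1) If $\psi(p)\to\infty$, then $\#\cT_p\leq p^{\psi(p)}$ for a set of primes of density one.

(2) For every $\epsilon>0$ there is an integer $E$ such that the following holds for all $p$ outside a set of upper density at most $\epsilon$. For every $m\geq 1$, a unit of $K$ which is a $p^{m+E}$-th power in each completion of $K$ above $p$ is a $p^m$-th power in $K$.
\end{corollary}

\begin{proof}
Let $p$ be odd, unramified in $K$ and prime to the class number. By class field theory, the Galois group above is isomorphic to the cokernel of (\ref{equ: reg}). Suppose that $e_r(p)<E$. Then $\#\cT_p\leq p^{rE}$. Moreover the inverse image of $p^{m+E}(\Z_p\otimes\co_K)$ under (\ref{equ: reg}) is contained in $p^m(\Z_p\otimes\cE)$, and the roots of unity of $K$ have order prime to $p$. By Thm.\ref{thm: multfree}, the upper density of the primes with $e_r(p)\geq E$ tends to $0$ as $E\to\infty$. Both assertions follow.
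\end{proof}

\begin{theorem}\label{thm: third}
Let $K$ be any number field and let $0\leq t<r/3$. For all integers $E\geq 3$ and all $R\geq E^{4r}$, the number of primes $p\leq R$ with $e_{t+1}(p)\geq E$ is $\ll_K\pi(R)E^{-(1-3t/r)/2}\log E$.
\end{theorem}

\begin{proof}
Let $N$ be the Galois closure of $K$. Let $\iota_1,\dots,\iota_r:K\to N\subset\bC$ be embeddings which define $r$ distinct archimedean places. Consider the datum with $\ell=d=r$, $W=0$ and
\begin{equation*}
  \alpha(x):=\big(\iota_k(\varepsilon_1^{x_1}\cdots\varepsilon_r^{x_r})\big)_{1\leq k\leq r}.
\end{equation*}
Let $p$ be odd and unramified, and let $\fp\mid p$. The map $y\mapsto\phi_{\fp}(\alpha(y))$ is the composite of (\ref{equ: reg}) with the $\Z_p$-linear map
\begin{equation*}
  \Z_p\otimes\co_K\lra\co_{\fp}^r,\qquad z\longmapsto\big(p(\sigma_{\fp}-p)\iota_k(z)\big)_k .
\end{equation*}
If $e_{t+1}(p)\geq E$, its image is thus contained in $V_0+p^E\co_{\fp}^r$, where $V_0$ is generated over $\co_{\fp}$ by $t$ vectors. Taking for $V$ the saturation of $V_0$, we see that $\fp$ is $(t,E)$-degenerate. Here $V$ depends on $\fp$ in an unknown way, as Def.\ref{def: deg} allows.

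By Dirichlet's unit theorem, $x\mapsto\log|\alpha(x)|$ identifies $\Z^r$ with a lattice of $\R^r$. If $T$ is a subtorus, this map sends the $x$ with $\alpha(x)\in T$ into a real subspace of dimension $r-b(T)$. Hence $\lambda(T)\geq b(T)$. Conditions (2) and (3) of Prop.\ref{prop: key} therefore follow from
\begin{equation}\label{equ: window}
  12g^2L\,E^{1+t/r}\ \leq\ \nu J\ <\ EL^2/C .
\end{equation}
Put
\begin{equation*}
  L:=\big\lfloor 24g^2C\,E^{t/r}\big\rfloor+1,\qquad \nu:=\big\lceil E^{(1+3t/r)/2}\big\rceil,\qquad J:=\big\lceil 12g^2L\,E^{1+t/r}/\nu\big\rceil .
\end{equation*}
We have $\nu\leq E$, so $\nu J\leq 24g^2LE^{1+t/r}$, and (\ref{equ: window}) holds. Since $J\ll E^{(1+t/r)/2}$, condition (1) holds for large $E$. Finally $\nu\log E+LJ\ll E^{(1+3t/r)/2}\log E$, and the theorem follows.
\end{proof}

\subsection{Proof of Prop.\ref{prop: key}}\label{sec: proof}
We first show that, under the hypotheses of the proposition, a polynomial as in Prop.\ref{prop: aux} cannot exist. We keep the notation $n$ and $\Omega$ of \S\ref{sec: 2}.

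\begin{lemma}\label{lem: nonexist}
There is a constant $C\geq 1$ with the following property. Suppose that conditions (1) and (3) of Prop.\ref{prop: key} hold, and that $U>CE^{\ell+d}$. Let $\sigma\in\Gal(N/\Q)$, and let $F\in\bC[X,Z]$ have degree at most $n$ in each $X_i$ and at most $J$ in each $Z_k$. If all the derivatives of $F$ along $\cW$ of order at most $E/2$ vanish on $\gamma_{\sigma}(\Omega)$, then $F=0$.
\end{lemma}

\begin{proof}
Suppose $F\neq 0$, and put $\kappa:=\ell+d$. We apply Thm.\ref{thm: zero} with $S:=\lfloor E/2\kappa\rfloor$ and
\begin{equation*}
  \Sigma:=\big\{\gamma_{\sigma}(x,y)\ \big|\ 0\leq x_i<LU/\kappa,\ 0\leq y_i<L/\kappa\big\}.
\end{equation*}
A product of $\kappa$ elements of $\Sigma$ lies in $\gamma_{\sigma}(\Omega)$. We obtain a constant $C_2\geq 1$, depending only on $\ell$ and $d$, and a subgroup $G'=A\times T\neq G_{\bC}$ with
\begin{equation}\label{equ: obstruction}
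  E^{a+c(T)}\cdot\#(\Sigma G'/G')\leq C_2\,(\nu U)^aJ^{b(T)},
\end{equation}
where $a$ is the codimension of $A$. We show that $C:=\kappa^{2\ell}C_2$ has the required property. We shall use the fact that a homomorphism from $\Z^{\ell}$ whose image has rank $m$ is injective on the span of some $m$ vectors of the standard basis.

We claim that $\lambda(T)\leq a$. Indeed, the points $\gamma_{\sigma}(x,0)$ of $\Sigma$ give at least $(LU/\kappa)^{\lambda(T)}$ classes modulo $G'$. If $\lambda(T)>a$, then (\ref{equ: obstruction}) implies
\begin{equation*}
  U\leq\kappa^{\ell}C_2\,\nu^aJ^{b(T)}\leq CE^{\ell+d},
\end{equation*}
contrary to the hypothesis.

Next, choose $a$ standard basis vectors which are linearly independent modulo $A$. Choose also $\lambda(T)$ standard basis vectors on whose span $\alpha$ is injective modulo $T$. The torus $T$ is defined by equations of the form $Z^j=1$, so $\sigma\circ\alpha$ is also injective modulo $T$ on this span. Let $x$ run through the first span and $y$ through the second. The points $\gamma_{\sigma}(x,y)$ are distinct modulo $G'$: the class of the first component determines $x$, and the class of the second then determines $y$. Hence
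\begin{equation*}
  \#(\Sigma G'/G')\geq(LU/\kappa)^a(L/\kappa)^{\lambda(T)},
\end{equation*}
and (\ref{equ: obstruction}) gives
\begin{equation*}
  (EL/\nu)^a\,L^{\lambda(T)}E^{c(T)}\leq CJ^{b(T)} .
\end{equation*}
By (1) we have $EL/\nu\geq L>C$. If $T=\bG_m^d$, then $a\geq 1$ and $b(T)=0$, so the last inequality is impossible. If $T\neq\bG_m^d$, we use $a\geq\lambda(T)$ to get $(EL^2/\nu)^{\lambda(T)}E^{c(T)}\leq CJ^{b(T)}$, which contradicts (3).
\end{proof}

We can now finish the proof. Let $C$ be as in Lem.\ref{lem: nonexist}, suppose that (1), (2) and (3) hold, and let $R\geq E^{2(\ell+d)}$. Call a prime $p$ \emph{exceptional} if it lies below a $(t,E)$-degenerate prime, and for each exceptional $p$ choose one such $\fp$.

Let $U>C\sqrt R$ be an integer. Then $U>CE^{\ell+d}\geq E^2$, so (\ref{equ: range}) holds. Condition (2) is (\ref{equ: count}). For $\sigma\in\Gal(N/\Q)$, let $\cP$ be the set of chosen primes $\fp$ with $p\in(U,2U]$ and $\sigma_{\fp}=\sigma$. By Prop.\ref{prop: aux} and Lem.\ref{lem: nonexist}, the inequality (\ref{equ: many}) fails for $\cP$. Summing over $\sigma$, we find
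\begin{equation*}
  \sum_{\substack{U<p\leq 2U\\ p\text{ exceptional}}}\log p\ \leq\ gC_1U\,\frac{\nu\log E+LJ}{E}.
\end{equation*}
Let $U$ run through the powers of $2$ in $(C\sqrt R,R]$. The corresponding intervals cover $(2C\sqrt R,R]$, the sum of these $U$ is at most $2R$, and each $\log p$ is at least $\frac12\log R$. So the number of exceptional primes in $(2C\sqrt R,R]$ is $\ll\pi(R)(\nu\log E+LJ)/E$. There are at most $2C\sqrt R$ other primes up to $R$, and $\sqrt R\ll\pi(R)/E$ because $E\leq R^{1/4}$. This proves Prop.\ref{prop: key}. \qed

\begin{thebibliography}{99}
\bibitem{AD}
Amoroso F., Dvornicich R., {\em A lower bound for the height in abelian extensions}, J. Number Theory 80, (2000), 260-272.

\bibitem{Ax}
Ax J., {\em On the units of an algebraic number field}, Illinois J. Math. 9, (1965), 584-589.

\bibitem{Ba}
Bachmann H., {\em There are infinitely many non-Wolstenholme and non-Wieferich primes}, preprint, arXiv:2612.09531, (2026).

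\bibitem{Bru}
Brumer A., {\em On the units of algebraic number fields}, Mathematika 14, (1967), 121-124.

\bibitem{Do}
Dobrowolski E., {\em On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34, (1979), 391-401.

\bibitem{EKW}
Emsalem M., Kisilevsky H., Wales D., {\em Ind\'ependance lin\'eaire sur $\overline{\Q}$ de logarithmes $p$-adiques de nombres alg\'ebriques et rang $p$-adique du groupe des unit\'es d'un corps de nombres}, J. Number Theory 19, (1984), 384-391.

\bibitem{Fe}
Fel'dman N. I., {\em Improved estimate for a linear form of the logarithms of algebraic numbers}, Mat. Sbornik 77, (1968), 423-436.

\bibitem{Gr}
Gras G., {\em Les $\theta$-r\'egulateurs locaux d'un nombre alg\'ebrique: conjectures $p$-adiques}, Canad. J. Math. 68, (2016), 571-624.

\bibitem{MR}
Maire C., Rougnant M., {\em A note on $p$-rational fields and the $abc$-conjecture}, Proc. Amer. Math. Soc. 148, (2020), 3263-3271.

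\bibitem{Ma}
Matsusaka T., {\em One of the numbers $Z_{\mathcal A}(3)$ and $Z_{\mathcal A}(5)$ is non-zero}, preprint, arXiv:2611.36287, (2026).

\bibitem{Ph}
Philippon P., {\em Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114, (1986), 355-383; errata et addenda, ibid. 115, (1987), 397-398.

\bibitem{Si}
Silverman J. H., {\em Wieferich's criterion and the $abc$-conjecture}, J. Number Theory 30, (1988), 226-237.

\bibitem{St}
Stewart C. L., {\em On divisors of Lucas and Lehmer numbers}, Acta Math. 211, (2013), 291-314.

\bibitem{Wa81}
Waldschmidt M., {\em Transcendance et exponentielles en plusieurs variables}, Invent. Math. 63, (1981), 97-127.

\bibitem{Wa00}
Waldschmidt M., {\em Diophantine approximation on linear algebraic groups}, Grundlehren der math. Wissenschaften 326, Springer, (2000).

\bibitem{Was}
Washington L. C., {\em Introduction to cyclotomic fields}, second edition, Graduate Texts in Math. 83, Springer, (1997).

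\bibitem{Yu}
Yu K., {\em $p$-adic logarithmic forms and a problem of Erd\H{o}s}, Acta Math. 211, (2013), 315-382.

\bibitem{WSS}
{\em Infinitude of non-Wall-Sun-Sun primes: At least $4.07\%$ of primes are non-Wall-Sun-Sun primes}, preprint, arXiv:2612.24870, (2026).
\end{thebibliography}
\end{document}
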